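\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\sq}{\phantom{1}\hfill$\qed$}
\def\la{\lambda}
\def\om{\omega}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\ze{\zeta}
\def\ep{\varepsilon}
\def\vth{\vartheta}
\def\equal{\stackrel{\mathbf{def}}{=}}

\title[Demazure slices and PBW filtrations]
{Demazure slices, PBW filtrations and Frobenius splittings
in types $E_7$ and $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
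\begin{abstract}
We use Demazure slices to compare the nonsymmetric Macdonald
polynomials at $t=\infty$ with the PBW characters of level-one
Demazure modules. The Cherednik-Orr conjecture predicts that they
coincide. We prove an inequality between them for all simply-laced
root systems, with equality at the extremal weights, and show that
the conjecture is false for $E_7$ and $E_8$. For $E_8$ it fails for
all dominant weights with at most four exceptions. The obstruction
is a short linear relation between roots. The same relation shows
that the PBW degeneration does not commute with Cartan products and
that degenerate flag varieties need not be projectively normal. It
also disproves, in every positive characteristic, the conjecture of
Lakshmibai, Mehta and Parameswaran on Frobenius splittings of the
blow-up of $G/P\times G/P$ along the diagonal.
\end{abstract}

\maketitle
{\em\small Key words: nonsymmetric Macdonald polynomials; Demazure
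slices; Weyl modules; PBW filtration; degenerate flag varieties;
Frobenius splitting.}

\tableofcontents

\section{\sc Introduction}
Cherednik and Kato \cite{ChK} identified the nonsymmetric Macdonald
polynomials at $t=\infty$, divided by their norms, with the graded
characters of {\em Demazure slices}. For antidominant weights, an
older conjecture of Cherednik and Orr \cite{ChO} describes the same
polynomials through the {\em PBW filtration} of thin level-one
Demazure modules. We put the two descriptions into one family and
find a first-order obstruction to their coincidence. It is nonzero
for $E_7$ and $E_8$. The obstruction is already visible in
finite-dimensional irreducible representations, and so it has
consequences for the geometry of ordinary flag varieties.

\subsection{\bf Major objectives}
Three conjectures are addressed here. Each of them concerns orders
of vanishing at one smooth point of a flag variety or of an affine
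Schubert variety.

\subsubsection{\sf The $E^\dag$-polynomials}
Let $\g$ be a simply-laced simple Lie algebra and $\la$ a dominant
weight. The level-one Demazure module $W_\la$ of $\g[z]$ is generated
by a vector $v$ of weight $\la$. It is graded by the degree in $z$
and filtered by the number of elements of $\g[z]$ applied to $v$.
Its {\em PBW character} $\PP_\la(X;q)$ records the sum of these two
degrees. Let
$$
\E_\la(X;q)\equal E_{-\la}(X^{-1};q^{-1},t\to\infty),
$$
which is $E^{\dag\ast}_{-\la}$ in the notation of \cite{ChK}. The
Cherednik-Orr conjecture states that $\E_\la=\PP_\la$.

Cherednik and E.~Feigin \cite{ChF} proved its extremal part for the
classical Lie algebras and (in the untwisted setting) for $G_2$.
E.~Feigin and Makedonskyi \cite{FM1,FM2} proved it for several
families of weights, including the multiples of cominuscule ones.

\subsubsection{\sf Degenerate flag varieties}
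Let $V_\la^a$ be the associated graded space of the irreducible
$\g$-module $V_\la$ for the PBW filtration. A vector group acts in
it, and the closure of the orbit of the highest line is the
{\em degenerate flag variety}
$\mathcal F^a_\la\subset\mathbb P(V_\la^a)$ of E.~Feigin \cite{Fe}.
The basic conjecture of this theory is that the natural map
\begin{equation}\label{cartan}
V^a_{\mu+\nu}\longrightarrow V^a_\mu\otimes V^a_\nu
\end{equation}
is injective. It would follow from Vinberg's conjecture that, for
a suitable homogeneous monomial order, the semigroup of essential
monomials is generated by those of the fundamental representations;
see \cite{FFL3,Go}. Both statements hold in types $A,C$
\cite{FFL1,FFL2,FFL3} and in some small ranks, for instance for
$G_2$ \cite{Go}. In types $A,C$ the varieties $\mathcal F^a_\la$
are projectively normal \cite{FFL3}.

\subsubsection{\sf Frobenius splittings}
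Let $X=G/P$ be a flag variety of dimension $N$ in characteristic
$p>0$. Lakshmibai, Mehta and Parameswaran \cite{LMP} conjectured that
$X\times X$ has a Frobenius splitting that vanishes to order
$(p-1)N$ along the diagonal. Equivalently, the blow-up of the
diagonal is split compatibly with the exceptional divisor. This
implies Wahl's conjecture on Gaussian maps in odd characteristic;
in characteristic zero Wahl's conjecture is a theorem of Kumar
\cite{Ku}. Such splittings were found for Grassmannians \cite{MP},
for minuscule $G/P$ \cite{BL}, in type $A$ \cite{LT}, in type $C$
\cite{Th}, and for $G_2$ with $p\ge 11$ \cite{Ha}.

\subsection{\bf Main results}
The fundamental weights $\om_i$ are numbered as in \cite{Bo}, and
$\vth$ is the highest root.

\subsubsection{\sf PBW characters}
For a graded character $\Phi$ and a weight $\eta$, let
$N_n(\Phi;\eta)$ be the sum of the coefficients of $q^jX_\eta$ in
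$\Phi$ over $j\le n$.

\begin{thm}\label{INEQ}
For any simply-laced $\g$ and dominant $\la$, one has
$N_n(\PP_\la;\eta)\le N_n(\E_\la;\eta)$ for all $n$ and $\eta$. The
coefficients of $X_\eta$ in $\PP_\la$ and $\E_\la$ coincide for
$\eta\in W(\la)$.
\end{thm}

Thus the extremal part of the conjecture is true for $E_6,E_7,E_8$.
The conjecture itself is not.

\begin{thm}\label{CO}
One has $\E_\la\neq\PP_\la$ in the following cases:

(i) $\g=E_8$ and $\la\notin\{0,\,\om_8,\,2\om_8,\,\om_1\}$;

(ii) $\g=E_7$, $(\la,\vth)\ge4$, and $\la$ belongs neither to
$\Z_+\om_1$ nor to $\{0,\om_1,\om_6\}+\Z_+\om_7$.

\noindent
In particular, the Cherednik-Orr conjecture fails for every regular
weight of $E_7$ and $E_8$.
\end{thm}

\subsubsection{\sf Cartan products and normality}
\begin{thm}\label{DEG}
(i) For $E_7$ and $E_8$, the map (\ref{cartan}) is not injective for
$\mu=\om_1$, $\nu=\om_2$. Consequently, Vinberg's conjecture fails in
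these types for every homogeneous monomial order.

(ii) The homogeneous coordinate ring of $\mathcal F^a_\la$ is not
normal for $E_7$ and $\la=\om_4$. It is not even seminormal for $E_8$
and $\la=\om_2$.
\end{thm}

\subsubsection{\sf Blowing up the diagonal}
The last example is defined over $\Z$, which gives the following.

\begin{thm}\label{LMP}
Let $G$ be of type $E_8$ over an algebraically closed field of
characteristic $p>0$. Let $P$ be a parabolic subgroup contained in
the maximal one attached to $\om_2$, for instance a Borel subgroup.
Set $X=G/P$ and $N=\dim X$. Then no Frobenius splitting of $X$
vanishes to order $\ge(p-1)N$ at a point, and no Frobenius splitting
of $X\times X$ vanishes to order $\ge(p-1)N$ along the diagonal.
\end{thm}

Let us describe the mechanism. The Demazure slice gives a filtration
of $W_\la$ with the character $\E_\la$, and this filtration
degenerates to the one that defines $\PP_\la$. If no dimensions drop,
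then the relations of the PBW-graded module are stable under the
derivation $f z^k\mapsto fz^{k+1}$. On roots $\rho$ lying in a
hyperplane $(h,\rho)=1$, this derivation is induced by an element
of $\h z$, and nothing can go wrong. However $E_8$ has a lattice vector
$\ga$ that is a sum of three roots and of no fewer, while $3\ga$ is a
sum of eight roots that all occur in shortest decompositions of
$\ga$. For $E_7$ there is a similar vector of length four whose
double is a sum of seven such roots. All our counterexamples come
from $8\ne 3\cdot3$ and $7\neq 2\cdot4$.

The calculations are done by hand with vertex operators. Apart from
Theorem \ref{INEQ}, we claim nothing for the types $A,D,E_6$ or for
the weights excluded in Theorem \ref{CO}. Theorem \ref{LMP} does not
decide Wahl's conjecture itself.

\section{\sc Root systems and Weyl modules}
Let $\g=\n^-\oplus\h\oplus\n$ be a complex simply-laced simple Lie
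algebra with the Weyl group $W$ and the lattices $Q\subset P$. We
identify $\h$ with $\h^*$ so that $(\rho,\rho)=2$ for the roots. For
any root $\rho$, let $f_\rho$ be a Chevalley basis element of weight
$-\rho$. Weight spaces are denoted by $M[\eta]$.

\subsection{\bf Weyl modules}
\subsubsection{\sf The definitions}
For dominant $\la$, the {\em global Weyl module} $\mathbb W_\la$ is
the maximal $\g$-integrable $\g[z]$-module generated by a vector $v$
of weight $\la$ such that $\n[z]v=0$. The action of $\h[z]$ on $v$
gives a graded polynomial ring $A_\la$, which acts on
$\mathbb W_\la$ by $\g[z]$-endomorphisms. The spaces
$\mathbb W_\la[w\la]$ are free of rank one over $A_\la$. The
{\em local Weyl module} is
$W_\la=\mathbb W_\la/\mathbb W_\la A_\la^+$, where $A_\la^+$ is the
augmentation ideal. It is graded, and its component of degree zero is
$V_\la$. By \cite{FL}, $\mathbb W_\la$ is free over $A_\la$ and
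$W_\la$ is a level-one Demazure module.

A {\em monomial} of length $m$ and degree $k$ is a product
$(f_{\rho_1}z^{k_1})\cdots(f_{\rho_m}z^{k_m})$ with $\rho_i>0$,
$k_i\ge0$ and $\sum k_i=k$. Let $W_{k,m}\subset W_\la$ be spanned by
the monomials of degree $k$ and length at most $m$ applied to $v$.
Then
$$
\PP_\la\equal\sum_{k,m\ge0}q^{k+m}\,\mathrm{ch}\,(W_{k,m}/W_{k,m-1}).
$$
The PBW filtration of $V_\la$ is $F_mV_\la=W_{0,m}=U(\g)_{\le m}\,v$.

Any $\la\in P$ is dominant for some choice of positive roots. When a
weight is given by coordinates below, such a choice is understood.

\subsubsection{\sf Vertex operators}
We use the lattice realization \cite{FK} of the level-one modules in
$\mathrm{Sym}\bigl(\oplus_{n>0}\h(-n)\bigr)\otimes\C[P]$. There
$W_\la=U(\g[z])e^\la$ and $v=e^\la$. Set
$$
H_\rho(x)=\sum_{n\ge0}h_n(\rho)x^n\equal
\exp\Bigl(-\sum_{n>0}\rho(-n)\frac{x^n}{n}\Bigr),
$$
and $h_n=0$ for $n<0$. We write $\bar h=-h(-1)$ for $h\in\h$, so that
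$h_1(\rho)=\bar\rho$.

Let $\rho_1,\dots,\rho_m$ be roots such that $(\rho_i,\rho_j)\ge0$,
and let $\kappa$ be their sum. The operators $f_{\rho_i}z^{k}$
commute. The product formula for vertex operators reads
\begin{equation}\label{vertex}
\prod_i(f_{\rho_i}z^{k_i})\,v=
\pm\Bigl[\prod_i x_i^{(\la,\rho_i)-1-k_i}\Bigr]
\Bigl(\Delta\prod_iH_{\rho_i}(x_i)\Bigr)\,e^{\la-\kappa},
\end{equation}
where $\Delta=\prod_{i<j}(x_i-x_j)^{(\rho_i,\rho_j)}$ and the square
brackets extract a coefficient. The sign does not depend on the $k_i$.
Commuting $f_\rho$ with $h(-1)$, we also obtain that
\begin{equation}\label{lower}
f_\rho\,e^{\eta+\rho}=\pm\bar\rho\,e^\eta,\qquad
f_\rho\,\bar h\,e^\eta=\pm(\rho,h)\,e^{\eta-\rho}
\quad\hbox{if }(\eta,\rho)=0,
\end{equation}
where the sign does not depend on $h$.

Let $\ell(\kappa)$ be the least number of roots with the sum
$\kappa\in Q$. Two roots with a negative scalar product can be merged
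or canceled. Hence (\ref{vertex}) applies to any
{\em shortest decomposition} of $\kappa$.

\subsection{\bf The systems $E_7$ and $E_8$}\label{sec:model}
\subsubsection{\sf Coordinates}
Let $(r,d,s)=(7,2,4)$ for $E_7$ and $(r,d,s)=(8,3,3)$ for $E_8$. The
coefficient of the simple root $\al_2$ in a root is at most $d$. It
equals $d$ for exactly $r$ roots $\be_1=\vth>\be_2>\dots>\be_r$. They
form a basis of $\h$, and $(\be_i,\be_j)=1+\delta_{ij}$. Set
\begin{equation}\label{key}
\ga\equal(\be_1+\dots+\be_r)/d,\qquad
\be_I\equal\ga-\sum_{i\in I}\be_i,
\end{equation}
where $I\subset\{1,\dots,r\}$ has $s-1$ elements. Then $\ga=2\om_2$ and
$(\ga,\ga)=14$ for $E_7$, while $\ga=\om_2$ and $(\ga,\ga)=8$ for
$E_8$. The $\be_I$ are exactly the roots in which $\al_2$ has the
coefficient $d-1$; there are $35$ and $28$ of them respectively.
One has
$$
(\ga,\be_i)=s,\quad(\ga,\be_I)=2,\quad
(\be_i,\be_I)=0\hbox{ for }i\in I,\quad
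(\be_i,\be_I)=1\hbox{ for }i\notin I,
$$
and $(\ga,\rho)<2$ for all other roots $\rho$.

We describe a weight $\la$ by the numbers $a_i=(\la,\be_i)$. These are
arbitrary integers whose sum is divisible by $d$, and
$$
(\la,\ga)=\frac1d\sum_i a_i,\qquad
(\la,\la)=\sum_i a_i^2-\frac{1}{r+1}\Bigl(\sum_i a_i\Bigr)^2.
$$
We abbreviate $a_I=(\la,\be_I)$, $f_i=f_{\be_i}$, $f_I=f_{\be_I}$, and
set
$$
\mathbf f_I\equal f_I\prod_{i\in I}f_i.
$$

\subsubsection{\sf Shortest decompositions}
\begin{lem}\label{SHORT}
Let $\kappa=\ga+\sum_i n_i\be_i$, where $n_i\in\Z$ and
$m=s+\sum_in_i\ge1$. Then $\ell(\kappa)\ge m$. Any decomposition of
$\kappa$ into $m$ roots consists of one root $\be_I$ and of the roots
$\be_i$, where $\be_i$ is taken $n_i+1$ times for $i\in I$ and $n_i$
times otherwise.
\end{lem}

{\it Proof.} One has $(\ga,\kappa)=s(m-1)+2$, and $(\ga,\rho)\le s$
for all roots. So at least $m$ roots are needed. If there are exactly
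$m$, the numbers $s-(\ga,\rho)$ add up to $s-2>0$. This number is $0$
for the $\be_i$, equals $s-2$ for the $\be_I$, and is larger for the
other roots. The multiplicities follow from the linear independence
of the $\be_i$. \sq

\smallskip
Thus $\ell(\ga)=s$, and the shortest decompositions of $\ga$ are
$\{\be_i\ (i\in I),\,\be_I\}$. The corresponding $\Delta$ is the
Vandermonde polynomial in $x_i$, $i\in I$. It does not depend on the
variable $x_I$ attached to $\be_I$.

\section{\sc Demazure slices and PBW characters}
\subsection{\bf Two filtrations}
\subsubsection{\sf Demazure slices}
Let
$$
\mathbb D_\la\equal U(\h+\n+z\g[z])\,v=U(z\n^-[z])\,vA_\la
\subset\mathbb W_\la.
$$
Up to a twist by the longest element $w_0$ and a shift of the grading,
this is the Demazure slice of \cite{ChK} with the antidominant label
$w_0\la$. We use the following known result; see
\cite[Sections 4.2 and 5.1]{ChK} and also \cite{Ka,FMO}.

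\begin{thm}\label{SLICE}
The module $\mathbb D_\la$ is free over $A_\la$, and the graded
character of $\mathbb D_\la/\mathbb D_\la A_\la^+$ is $\E_\la$. \sq
\end{thm}

\subsubsection{\sf The degeneration}
For a monomial $M$ and $\ep\in\C$, let $M(\ep)$ be obtained by
replacing each factor $f_\rho z^k$ with $f_\rho z^k(1+\ep z)$. Let
$G_n(\ep)\subset W_\la$ be spanned by the vectors $M(\ep)v$ such that
the length plus the degree of $M$ is at most $n$. The shift
$z\mapsto z+1$ used in the next proof appears in a similar role in
\cite{FM2}.

\begin{prop}\label{TWO}
One has $\dim G_n(0)[\eta]=N_n(\PP_\la;\eta)$, and
$\dim G_n(\ep)[\eta]=N_n(\E_\la;\eta)$ for $\ep\neq0$.
\end{prop}

{\it Proof.} The first claim holds because
$G_n(0)=\oplus_kW_{k,n-k}$. Multiplication by $\ep^k$ in degree $k$
takes $G_n(1)$ to $G_n(\ep)$, so we may assume that $\ep=1$.

Let $W'$ be the pull-back of $W_\la$ under the automorphism
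$z\mapsto z+1$ of $\g[z]$. There is a homomorphism
$\pi:\mathbb W_\la\to W'$ preserving $v$, and $A_\la$ acts through a
character on its image. The polynomials $(1+z)^{j+1}$ with $j\le k$
have the same span as the $z^j(1+z)$ with $j\le k$. Therefore $\pi$
maps the part of $\mathbb D_\la$ of degree $\le n$ onto $G_n(1)$.

Choose a homogeneous weight basis of $\mathbb D_\la$ over $A_\la$.
The images of its elements of degree $\le n$ span $G_n(1)$. Since
$1+z$ is invertible modulo any power of $z$, we have $G_n(1)=W_\la$
for large $n$. The rank of $\mathbb D_\la$ is at most the rank
$\dim W_\la$ of $\mathbb W_\la$. Hence the images of the basis
elements are linearly independent, and Theorem \ref{SLICE} gives the
claim. \sq

\smallskip
{\it Proof of Theorem \ref{INEQ}.} Vectors $Mv$ that form a basis of
$G_n(0)[\eta]$ remain independent after the deformation to $M(\ep)v$
for generic $\ep$. This gives the inequality.

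Let $\la\neq0$ and $\eta\in W(\la)$. The free module
$\mathbb D_\la[\eta]$ has rank one. If its generator has degree $n$,
then the coefficient of $X_\eta$ in $\E_\la$ is $q^n$. Consider the
graded homomorphism $\mathbb W_\la\to V_\la\otimes\C[z]$ sending $v$ to
$v\otimes1$. The ring $A_\la$ acts through a surjection onto $\C[z]$.
So the image of $\mathbb D_\la$ is $\oplus_m F_mV_\la\otimes z^m$, and
its component of weight $\eta$ is generated over $\C[z]$ in degree $n$.
Thus $n$ is the PBW degree of the line $V_\la[\eta]=W_\la[\eta]$. \sq

\subsection{\bf The obstruction}
\subsubsection{\sf A linear system}
Fix $\la$ and $\kappa\in Q$. Take a shortest decomposition
$\kappa=\rho_1+\dots+\rho_m$ and integers $n_i$ such that
$$
0\le n_i<(\la,\rho_i),\qquad \sum_in_i=\deg\Delta+1.
$$
We attach to these data the following equation on $h\in\h$:
\begin{equation}\label{system}
\Bigl[\prod_ix_i^{n_i}\Bigr]\Bigl(\Delta\sum_it(\rho_i)\,x_i\Bigr)=0,
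\quad\hbox{where }t(\rho)\equal(h,\rho)-1.
\end{equation}

\begin{prop}\label{OBS}
If for some $\kappa$ the system of all equations (\ref{system}) has no
solution $h$, then $\E_\la\neq\PP_\la$.
\end{prop}

{\it Proof.} Let $\eta=\la-\kappa$ and $m=\ell(\kappa)$. For the data
above, let $M$ be the monomial with $k_i=(\la,\rho_i)-1-n_i\ge0$. All
such $M$ have the same degree $k=(\la,\kappa)-(\kappa,\kappa)/2-1$.
Let $M'$ be the derivative of $M(\ep)$ at $\ep=0$, and let $c_i$ be
the coefficient of $x_i^{-1}\prod_jx_j^{n_j}$ in $\Delta$. By
(\ref{vertex}),
$$
Mv=\pm\Bigl(\sum_ic_i\bar\rho_i\Bigr)e^\eta,\qquad
M'v=\pm\Bigl(\sum_ic_i\Bigr)e^\eta,
$$
with the same sign. Equation (\ref{system}) says that
$(h,\sum c_i\rho_i)=\sum c_i$. If the system has no solution, then
there is a linear combination $L$ of the monomials $M$ such that
$Lv=0$ and $L'v=e^\eta$.

The vector $\ep^{-1}L(\ep)v$ belongs to $G_{k+m}(\ep)$ and tends to
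$e^\eta$ as $\ep\to0$. On the other hand, $e^\eta$ has degree $k+1$,
and the component of $G_{k+m}(0)[\eta]$ of this degree is
$W_{k+1,m-1}[\eta]=0$. Adding this vector to a deformed basis of
$G_{k+m}(0)[\eta]$, we obtain
$\dim G_{k+m}(\ep)[\eta]>\dim G_{k+m}(0)[\eta]$ for generic $\ep$.
Now use Proposition \ref{TWO}. \sq

\smallskip
Let us prove Theorem \ref{CO}. We write $t_i=t(\be_i)$ and
$t_I=t(\be_I)$. Formulas (\ref{key}) give, for any $h$ and $I$,
\begin{equation}\label{tkey}
d\,\Bigl(s+t_I+\sum_{i\in I}t_i\Bigr)=r+\sum_{i=1}^rt_i.
\end{equation}
Here $\la$ is dominant for the positive roots fixed in Section
\ref{sec:model}, so $a_1\ge\dots\ge a_r$.

\subsubsection{\sf The case of $E_8$}
The coefficients of the simple roots in the roots we need are
\begin{align*}
\be_1&=(2,3,4,6,5,4,3,2),&\be_8&=(1,3,3,5,4,3,2,1),\\
\be_{18}&=(2,2,3,4,3,2,1,0),&\be_{78}&=(2,2,4,5,4,3,2,1).
\end{align*}
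If $\la\neq\om_1$ and $\la\notin\Z_+\om_8$, then
$$
a_1\ge3,\quad a_8\ge2,\quad a_{i8}\ge a_{18}\ge1,\quad a_{78}\ge2.
$$
Take $\kappa=\ga$. Then $\Delta=x_i-x_j$ for $I=\{i,j\}$. The
coefficient of $x_1^2$ for $I=\{1,8\}$ gives $t_1=0$. The coefficient
of $x_ix_8$ for $I=\{i,8\}$ gives $t_i=t_8$ for all $i$. The
coefficient of $x_7x_I$ for $I=\{7,8\}$ gives $t_{78}=0$. So
(\ref{tkey}) becomes $9=8$.

Let $\la=m\om_8=m\be_1$ with $m\ge3$, and take $\kappa=\ga+\be_1$. For
$I=\{i,j\}\not\ni1$, the shortest decomposition
$\be_1+\be_i+\be_j+\be_I$ has
$$
\Delta=(x_1-x_i)(x_1-x_j)(x_1-x_I)(x_i-x_j),
$$
and the scalar products of its roots with $\la$ are $2m,m,m,m$. The
coefficients of $x_1^4x_i$, $x_1^3x_i^2$ and $x_1^3x_ix_I$ give
$t_1=0$, $t_i=t_1$ and $t_I=t_1$. Since $i\ge2$ is arbitrary, we arrive
again at $9=8$. This proves $(i)$.

\subsubsection{\sf The case of $E_7$}
Here
\begin{align*}
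\be_1&=(2,2,3,4,3,2,1),&\be_{167}&=(0,1,1,2,2,2,1),\\
\be_3&=(1,2,2,4,3,2,1),&\be_{237}&=(1,1,1,1,1,1,1),\\
\be_7&=(1,2,2,3,2,1,0),&\be_{267}&=(1,1,1,2,2,2,1).
\end{align*}
The assumptions of $(ii)$ mean that $a_1\ge4$, $a_7\ge2$ and
$a_{167}\ge1$. Then $\la$ is $\om_4$ or a sum of at least two
fundamental weights, and it is not $2\om_1$, $\om_1+\om_7$ or $2\om_7$.
Hence $a_3\ge3$, $a_{267}\ge2$ and $a_{2j7}\ge a_{237}\ge1$ for
$3\le j\le6$. For $\kappa=\ga$, the system (\ref{system}) contains the
following equations:
$$
\begin{array}{lll}
I&\hbox{monomial}&\hbox{equation}\\ \hline
\{1,6,7\}&x_1^3x_6&t_1=0\\
\{2,j,7\},\ 3\le j\le6\quad&x_2^2x_jx_7&t_j=t_7\\
\{2,3,7\}&x_2^2x_3^2&t_2=t_3\\
\{2,6,7\}&x_2^2x_6x_I&t_{267}=0.
\end{array}
$$
Now (\ref{tkey}) for $I=\{2,6,7\}$ reads $8+6t_7=7+6t_7$. This proves
$(ii)$. \sq

\section{\sc Degenerate flag varieties}
\subsection{\bf Lowest terms}
\subsubsection{\sf Expanding sections}
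Fix an ordering of the positive roots. The {\em expansion} of
$\varphi\in V_\la^*$ is the polynomial
\begin{equation}\label{expand}
\varphi\Bigl(\prod_{\rho>0}\exp(y_\rho f_\rho)\,v\Bigr).
\end{equation}
It is the expression in the big cell of the corresponding section of
the line bundle $L_\la$ on the flag variety. It has no terms of
degree $\le m$ if and only if $\varphi$ annihilates $F_mV_\la$. Let
$S_\la$ be the span of the lowest homogeneous terms of all expansions.
Then $S_\la=(V_\la^a)^*$, and the map (\ref{cartan}) is dual to the
multiplication $S_\mu\otimes S_\nu\to S_{\mu+\nu}$. The homogeneous
coordinate ring of $\mathcal F^a_\la$ is
$\oplus_{m\ge0}(S_\la)^m\,T^m\subset\C[y,T]$; see \cite{Fe,FFL3}.

\subsubsection{\sf Essential monomials}
Fix a {\em homogeneous} monomial order, i.e.\ one that refines the
total degree. The {\em essential} exponents for $\la$ are the smallest
exponents of the nonzero expansions. They form a set
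$\mathrm{es}(\la)$ of cardinality $\dim V_\la$, and
$\mathrm{es}(\mu)+\mathrm{es}(\nu)\subset\mathrm{es}(\mu+\nu)$. Suppose
that this inclusion is an equality. Then $S_\mu S_\nu$ contains
polynomials with $\dim V_{\mu+\nu}$ distinct smallest exponents, and so
(\ref{cartan}) is injective. Therefore the second claim of Theorem
\ref{DEG}, $(i)$ follows from the first.

\subsection{\bf Cartan products}
Let us prove the first claim. It suffices to consider $E_7$. Indeed,
$E_7$ is a Levi subalgebra of $E_8$. The weight spaces of an
irreducible $E_8$-module that differ from the highest one by roots of
$E_7$ form an irreducible $E_7$-module, with its own PBW filtration.

In the coordinates $(a_1,\dots,a_7)$, let
$$
\mu=\be_1=(2,1,1,1,1,1,1),\qquad\nu=(2,2,2,1,1,1,1).
$$
Then $(\nu,\nu)=7/2$, so $\nu\in W(\om_2)$. Also $(\mu,\nu)=2$, and the
stabilizer of $\nu$ is transitive on the roots with this property.
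Hence $(\mu,\nu)$ is conjugate to $(\om_1,\om_2)$ as a pair. Set
$$
\la=\mu+\nu=(4,3,3,2,2,2,2),\qquad\eta=\la-\ga.
$$
One has $(\la,\ga)=9$ and $(\eta,\eta)=11/2$, so
$\eta\in W(\om_1+\om_7)$. Let $U=V_\mu\otimes V_\nu\supset V_\la$ carry
the tensor product filtration. We claim that
\begin{equation}\label{count}
\dim F_4U[\eta]\ge17,\quad\dim\,(U/V_\la)[\eta]\le6,\quad
\dim F_4V_\la[\eta]\le10.
\end{equation}
This gives $F_4U\cap V_\la\neq F_4V_\la$, which is the required
non-injectivity. Below $i\in\{2,3\}$, and $j,k,l$ are distinct elements
of $\{4,5,6,7\}$.

\subsubsection{\sf The first estimate}
Choose one $k$ for every $j$, and consider the vectors
\begin{align*}
&f_jv_\mu\otimes f_2f_kf_{2jk}v_\nu,&
&f_1f_jv_\mu\otimes f_kf_{1jk}v_\nu,\\
&f_kf_{ijk}v_\mu\otimes f_if_jv_\nu,&
&f_4f_{234}v_\mu\otimes f_2f_3v_\nu.
\end{align*}
There are $4+4+8+1=17$ of them, all in $F_4U[\eta]$. We have
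$(\mu,\be_I)=1$ for $1\notin I$, and
$(\nu,\be_{1jk})=(\nu,\be_{2jk})=1$. By (\ref{vertex}), the factor
$f_2f_3v_\nu$ is $\pm(\bar\be_3-\bar\be_2)$ times an exponential, and
every other factor is $\pm$ an exponential. So the vectors are
nonzero. The weights of their first factors are pairwise distinct.

\subsubsection{\sf The second estimate}
Let $\mu=\om_1$ and $\nu=\om_2$ for a moment. Apart from $V_\nu$, the
components of $\g\otimes V_\nu$ are of the form $V_{\nu+\rho}$ for
roots $\rho$, and each occurs at most once. A weight of square norm
$11/2$ can occur in $V_{\nu+\rho}$ only if $(\nu,\rho)\ge0$, and it
does not occur in $V_\nu$. The root $\rho$ must be dominant for the
Levi subsystem $A_6$. This leaves one root for each of the values
$(\nu,\rho)=2,1,0$, and the corresponding highest weights are
$$
\om_1+\om_2,\qquad\om_5,\qquad\om_1+\om_7.
$$
The difference $\om_5-(\om_1+\om_7)$ is the highest root of the
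subsystem $D_5$ spanned by $\al_2,\dots,\al_6$, and $\om_5$ restricts
to the highest weight of its adjoint representation. So $\om_1+\om_7$
has multiplicity $5$ in $V_{\om_5}$. The total is at most $5+1$.

\subsubsection{\sf The third estimate}
By Lemma \ref{SHORT}, the space $F_4V_\la[\eta]$ is spanned by the
vectors $\mathbf f_Iv$. Formula (\ref{vertex}) gives
\begin{equation}\label{det}
\mathbf f_Iv=\pm\,h_{a_I-1}(\be_I)\,
\det\bigl(h_{a_b-3}(\be_b),\ h_{a_b-2}(\be_b),\
h_{a_b-1}(\be_b)\bigr)_{b\in I}\ e^\eta,
\end{equation}
where the rows are indexed by $b\in I$. Here
$a_I=9-\sum_{b\in I}a_b$ must be positive. The determinant vanishes
for $I=\{j,k,l\}$. Put $u_{ij}=\bar\be_j(\bar\ga-\bar\be_i-\bar\be_j)$.
Omitting the signs and $e^\eta$, the remaining vectors are
$$
\begin{array}{ll}
I=\{1,j,k\}:\quad&\bar\be_1(\bar\be_k-\bar\be_j),\\[2pt]
I=\{i,j,k\}:&\bar\be_I(\bar\be_k-\bar\be_j)=u_{ik}-u_{ij},\\[2pt]
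I=\{2,3,j\}:&(\bar\be_3-\bar\be_2)\bar\be_j-h_2(\be_3)+h_2(\be_2).
\end{array}
$$
The first line spans at most $3$ dimensions and the second at most $6$.
The difference of two vectors from the third line is
$(u_{2k}-u_{2j})-(u_{3k}-u_{3j})$, so this line adds at most one more.
This proves (\ref{count}) and Theorem \ref{DEG}, $(i)$. \sq

\subsection{\bf Normality}\label{sec:normal}
\subsubsection{\sf Three sections}
We return to both types. Assume that $(\la,\ga)=(\ga,\ga)/2+1$, and let
$\eta=\la-\ga$. By (\ref{vertex}),
$$
\mathbf f_Iv=\bar h_I\,e^\eta\quad\hbox{for some }h_I\in Q.
$$
Write $y_i=y_{\be_i}$ and $\mathbf y_I=y_{\be_I}\prod_{i\in I}y_i$. The
coefficient of $\mathbf y_I$ in the expansion of $\varphi$ is
$\varphi(\mathbf f_Iv)$. Hence any linear relation between the $h_I$ is
satisfied by the coefficients of $\mathbf y_I$ in every expansion, and
so in every element of $S_\la$.

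We say that $\varphi$ {\em begins with} a homogeneous polynomial if the
expansion of $\varphi$ is this polynomial plus terms of higher degree.

\begin{lem}\label{THREE}
Let $b$ be an index with $a_b=s$, so that $(\eta,\be_b)=0$. Set
$$
\mu_b=\sum_I(\be_b,h_I)\,\mathbf y_I,\qquad
A_b=\frac12\sum_{I\ni b}(\be_b,h_I)\,\mathbf y_I,\qquad
p_b=A_b/y_b.
$$
Let $\varphi_\pm$ be the coefficients of $e^{\eta\pm\be_b}$, considered
as elements of $V_\la^*$. Up to signs, $\varphi_+$ begins with $p_b$,
$\varphi_-\circ f_b$ begins with $\mu_b$, and $\varphi_-$ begins with
$y_b(\mu_b-A_b)$.
\end{lem}

{\it Proof.} We apply Lemma \ref{SHORT} to $\ga-\be_b$, $\ga$ and
$\ga+\be_b$.

The shortest monomials for $\ga-\be_b$ are $\mathbf f_I/f_b$ with
$I\ni b$. By (\ref{vertex}) they send $v$ to multiples
$c_Ie^{\eta+\be_b}$. By (\ref{lower}), $h_I=\pm c_I\be_b$, with a sign
that is independent of $I$. This gives the first claim.

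By (\ref{lower}) again,
$f_b\mathbf f_Iv=\pm(\be_b,h_I)e^{\eta-\be_b}$ with a sign independent
of $I$. This gives the second claim. The shortest monomials for
$\ga+\be_b$ are the $f_b\mathbf f_I$. Those with $I\ni b$ contain
$f_b^2$ and enter (\ref{expand}) with the factor $1/2$. This gives the
third claim. \sq

\subsubsection{\sf The case of $E_7$}
Take $\la=(4,3,3,2,2,1,1)$. Then $(\la,\ga)=8$ and $(\la,\la)=12$. The
dominant weights of this square norm are $\om_4$ and $\om_1+2\om_7$.
The second has scalar product $4$ with one root only, whereas
$(\la,\rho)=4$ for $\rho=\be_1,\be_{467},\be_{567}$. So
$\la\in W(\om_4)$. By (\ref{det}),
$$
h_{146}=\pm\be_1,\qquad h_{246}=\pm\be_{246},\qquad
h_{357}=\pm\be_{357},
$$
and $\be_1=\be_{246}+\be_{357}$ by (\ref{key}). The polynomial $A_1$
contains $\mathbf y_{146}$ but neither $\mathbf y_{246}$ nor
$\mathbf y_{357}$. Hence $A_1\notin S_\la$. However, by Lemma
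\ref{THREE}, the element $Z=A_1T$ satisfies the equation
$$
Z^2-(\mu_1T)\,Z+(p_1T)\bigl(y_1(\mu_1-A_1)T\bigr)=0
$$
over the homogeneous coordinate ring. It belongs to the field of
fractions, because $S_\la$ contains $1$ and all $y_\rho$ with
$(\la,\rho)>0$. So this ring is not normal.

\subsubsection{\sf The case of $E_8$}
Take
\begin{equation}\label{e8weight}
\la=(3,3,2,2,2,1,1,1).
\end{equation}
Then $(\la,\ga)=5$ and $(\la,\la)=8$. Since $\la$ is not twice a root,
$\la\in W(\om_2)$. Let $b\in\{1,2\}$, $j,j'\in\{3,4,5\}$ and
$k\in\{6,7,8\}$. By (\ref{vertex}), the nonzero $h_I$ are
\begin{equation}\label{hlist}
h_{bk}=\pm\be_b,\qquad h_{jk}=\pm\be_{jk},\qquad
h_{jj'}=\pm(\be_j-\be_{j'}).
\end{equation}
Formula (\ref{key}) gives
$\be_1+\be_2=\be_{36}+\be_{47}+\be_{58}$. Hence, for suitable signs,
\begin{equation}\label{five}
\bigl(\mathbf f_{16}\pm\mathbf f_{26}\pm\mathbf f_{36}\pm
\mathbf f_{47}\pm\mathbf f_{58}\bigr)\,v=0.
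\end{equation}

Let $V_\Z\subset V_\la$ be the lattice generated from $v$ by the
divided powers of the $f_\rho$. Let $\mathcal S\subset\Z[y,T]$ be the
ring generated by the elements $FT$ such that some functional that is
integral on $V_\Z$ begins with $F$.

\begin{prop}\label{CUSP}
The cubic polynomial $A=A_1$ has integer coefficients. It contains
$\mathbf y_{16}$ with the coefficient $\pm1$, and it does not contain
$\mathbf y_{26},\mathbf y_{36},\mathbf y_{47},\mathbf y_{58}$. The
elements $A^2T^2$ and $A^3T^3$ belong to $\mathcal S$.
\end{prop}

{\it Proof.} The first two claims follow from (\ref{hlist}). The roots
$\be_1$ and $\be_2$ have the same scalar products with $h_{jk}$ and
$h_{jj'}$. So there is a polynomial $B$ such that
$$
\mu_1=2A_1+A_2+B,\qquad\mu_2=A_1+2A_2+B.
$$
Set $\ze=A_1+A_2+B$. By Lemma \ref{THREE}, there are functionals that
begin with
\begin{equation}\label{list}
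p_1,\quad p_2,\quad A_1+\ze,\quad A_2+\ze,\quad y_1\ze,\quad y_2\ze.
\end{equation}

We need two more. Let $\{b,c\}=\{1,2\}$. By Lemma \ref{SHORT}, the
shortest monomials for $\ga+\be_c-\be_b$ are $f_cf_kf_{bk}$ for
$k\ne b$. They annihilate $v$ unless $a_{bk}>0$, i.e.\ unless
$k\in\{6,7,8\}$. Since $(\eta+\be_b,\be_c)=1$, we have
$f_ce^{\eta+\be_b}=\pm e^{\eta+\be_b-\be_c}$. Hence the coefficient of
$e^{\eta+\be_b-\be_c}$ begins with $\pm y_cp_b$.

All these functionals are integral on $V_\Z$. Indeed,
\begin{gather*}
e^{\eta+\be_b}=\pm f_6f_{b6}\,v,\qquad
e^{\eta+\be_b-\be_c}=\pm f_c\,e^{\eta+\be_b},\\
e^{\eta-\be_b}=\pm\tfrac12f_b^2\,e^{\eta+\be_b}.
\end{gather*}
Every step here applies the divided power $f_\rho^m/m!$ to an extremal
vector whose weight has the scalar product $m$ with $\rho$. So these
vectors generate the corresponding extremal weight spaces of $V_\Z$.

Thus the polynomials (\ref{list}), $y_1p_2$, $y_2p_1$ and
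$\delta=A_1-A_2$, multiplied by $T$, lie in $\mathcal S$. Using
$A_b=y_bp_b$, we obtain successively
\begin{align*}
A\,\delta&=(A+\ze)\,\delta-(y_1\ze)\,p_1+(y_2\ze)\,p_2,\\
A\,y_1p_2&=(A+\ze)(y_1p_2)-(y_1\ze)\,p_2,\\
A^2&=A\,\delta+(y_1p_2)(y_2p_1),\\
A^3&=A^2\delta+(A\,y_1p_2)(y_2p_1).
\end{align*}
This gives the last claim. \sq

\smallskip
By (\ref{five}), $A\notin S_\la$. So $AT$ is not in the homogeneous
coordinate ring of $\mathcal F^a_\la$, whereas its square and its cube
are. The ring is not seminormal, and Theorem \ref{DEG} is proved. \sq

\subsubsection{\sf An example}
The same weight gives an explicit instance of Theorem \ref{CO}. For
$\la$ from (\ref{e8weight}), the weight $\eta$ is conjugate to $\om_7$,
and $\om_2-\om_7$ is the highest root of $E_6$. So $V_\la[\eta]$ has
dimension $6$, and it is spanned by the vectors $\bar h_Ie^\eta$ from
(\ref{hlist}). The space $W_\la[\eta]$ has one more vector, $e^\eta$,
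of degree $1$ and PBW degree $3$. The proof of Proposition \ref{OBS}
applied to (\ref{five}) shows that $G_3(1)[\eta]=W_\la[\eta]$. Also
$G_2(1)[\eta]=0$, since $\ell(\ga)=3$. Hence the coefficient of
$X_\eta$ is $6q^3+q^4$ in $\PP_\la$ and $7q^3$ in $\E_\la$.

\section{\sc Frobenius splittings}
\subsection{\bf Proof of Theorem \ref{LMP}}
Let $\Bbbk$ be the ground field and $\omega_X$ the canonical bundle.
We use the following standard facts \cite[Section 1.3]{BK}. Sections
$\sigma$ of $\omega_X^{1-p}$ correspond to $p^{-1}$-linear maps
$\theta:\mathcal O_X\to\mathcal O_X$. In local coordinates
$y_1,\dots,y_N$, one has $\theta(F)=\mathrm{Tr}(\sigma F)$. Here
$\mathrm{Tr}$ sends $c\prod y_i^{n_i}$ to
$c^{1/p}\prod y_i^{(n_i+1)/p-1}$ if these exponents are integers, and
to $0$ otherwise. The map $\theta$ is a splitting if $\theta(1)=1$.
For projective $X$, a multiple of $\sigma$ is a splitting if and only
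if $\tau(\sigma)\neq0$, where the linear form $\tau$ is the coefficient
of $\prod y_i^{p-1}$.

\subsubsection{\sf Reduction to a point}
Suppose that $\Sigma\in H^0(X,\omega_X^{1-p})^{\otimes2}$ splits
$X\times X$ and vanishes to order $\ge(p-1)N$ along the diagonal. Then
$(\tau\otimes\tau)\Sigma\ne0$. So the section
$(\tau\otimes\mathrm{id})\Sigma$ is nonzero at some $x\in X$. A multiple
of the restriction of $\Sigma$ to $X\times\{x\}$ is a splitting of $X$,
and it vanishes to order $\ge(p-1)N$ at $x$. Thus the second claim of
the theorem follows from the first.

\subsubsection{\sf Extracting a $p$-th root}
Suppose that a splitting $\theta$ of $X$ vanishes to order $\ge(p-1)N$
at a point. By homogeneity, this is the base point. The formula for
$\mathrm{Tr}$ gives
\begin{equation}\label{order}
\mathrm{ord}\,\theta(F)\ \ge\
\frac{\mathrm{ord}\,F+(p-1)N+N}{p}-N\ =\ \frac{\mathrm{ord}\,F}{p}
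\end{equation}
for the orders of vanishing at this point.

Take $\la$ from (\ref{e8weight}), and choose the positive roots so that
$\la=\om_2$. By the assumption on $P$, the line bundle $L=L_\la$ is
defined on $X$, and $H^0(X,L)=\mathrm{Hom}(V_\Z,\Bbbk)$. Order the
positive roots so that those orthogonal to $\la$ come last in
(\ref{expand}). Then the expansions depend only on the $y_\rho$ with
$(\la,\rho)>0$. These belong to a system of local coordinates of $X$ at
the base point, and (\ref{expand}) is the local expression of a section
in a fixed trivialization of $L$.

Write $p=2i+3j$ with $i,j\ge0$. By Proposition \ref{CUSP}, $A^p$ is an
integral linear combination of $p$-fold products of initial terms of
integral functionals, and we may keep only the products of total degree
$3p$. The same combination of products of sections is a section $\xi$
of $L^p$ over $\Bbbk$ with the local expression
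$$
A^p+F,\qquad\mathrm{ord}\,F>3p.
$$
The splitting induces a map $H^0(X,L^p)\to H^0(X,L)$, which is given by
$\theta$ in the chosen trivialization. The image $\varphi$ of $\xi$ has
the expansion $A+\theta(F)$, and $\mathrm{ord}\,\theta(F)>3$ by
(\ref{order}). Therefore
$$
\varphi(\mathbf f_{16}v)=\pm1,\qquad
\varphi(\mathbf f_{26}v)=\varphi(\mathbf f_{36}v)=
\varphi(\mathbf f_{47}v)=\varphi(\mathbf f_{58}v)=0.
$$
This contradicts (\ref{five}), which holds in $V_\Z$. \sq

\subsection{\bf Concluding remarks}
\subsubsection{\sf Some perspectives}
The roots $\be_1,\dots,\be_r$ are the vertices of a facet of the convex
hull of the root system. Its equation is $(\ga/s,\cdot)=1$, and $\ga/s$
is not a weight. In types $A,D,E_6$, all facets are given by minuscule
weights (see \cite{CM}), so our construction has no analog there. This
does not prove any of the three conjectures in those types, because
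Proposition \ref{OBS} tests only monomials of the least possible length.

Two more questions are left open here. We show that the coordinate
rings in Theorem \ref{DEG} are not normal, but we do not know whether
the projective varieties themselves are normal. Also, our example for
$E_7$ does not exclude seminormality, and it leaves the conjecture of
\cite{LMP} undecided in that type.

\subsubsection{\sf Conclusion}
The polynomial $\E_\la$ is the character of a filtration of the thin
Demazure module for every simply-laced root system. This filtration is
$G_n(1)$, and it comes from the Demazure slice. The filtration $G_n(0)$
built from the PBW degree agrees with it at the extremal weights, but
it is strictly smaller for almost all weights of $E_7$ and $E_8$. The
relations responsible for the difference also prevent the theory of
degenerate flag varieties, and the splittings of maximal multiplicity,
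from extending from types $A$ and $C$ to all root systems.

\begin{thebibliography}{FFL3}

\bibitem[Bo]{Bo} N.~Bourbaki, {\em Groupes et alg\`ebres de Lie},
Ch.~4--6, Hermann, Paris (1968).

\bibitem[BK]{BK} M.~Brion and S.~Kumar, {\em Frobenius splitting
methods in geometry and representation theory}, Progress in
Mathematics 231, Birkh\"auser (2005).

\bibitem[BL]{BL} J.~Brown and V.~Lakshmibai, {\em Wahl's conjecture for
a minuscule $G/P$}, Proc. Indian Acad. Sci. Math. Sci. 119 (2009).

\bibitem[CM]{CM} P.~Cellini and M.~Marietti, {\em Root polytopes and
Borel subalgebras}, Int. Math. Res. Not. (2015).

\bibitem[ChF]{ChF} I.~Cherednik and E.~Feigin, {\em Extremal part of
the PBW-filtration and nonsymmetric Macdonald polynomials}, Adv. Math.
282 (2015).

\bibitem[ChK]{ChK} I.~Cherednik and S.~Kato, {\em Nonsymmetric
Rogers-Ramanujan sums and thick Demazure modules}, Adv. Math. 374
(2020).

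\bibitem[ChO]{ChO} I.~Cherednik and D.~Orr, {\em Nonsymmetric
difference Whittaker functions}, Math. Z. 279 (2015).

\bibitem[Fe]{Fe} E.~Feigin, {\em $\mathbb G_a^M$ degeneration of flag
varieties}, Selecta Math. 18 (2012).

\bibitem[FFL1]{FFL1} E.~Feigin, G.~Fourier and P.~Littelmann, {\em PBW
filtration and bases for irreducible modules in type $A_n$},
Transform. Groups 16 (2011).

\bibitem[FFL2]{FFL2} E.~Feigin, G.~Fourier and P.~Littelmann, {\em PBW
filtration and bases for symplectic Lie algebras}, Int. Math. Res. Not.
(2011).

\bibitem[FFL3]{FFL3} E.~Feigin, G.~Fourier and P.~Littelmann,
{\em Favourable modules: filtrations, polytopes, Newton-Okounkov bodies
and flat degenerations}, Transform. Groups 22 (2017).

\bibitem[FM1]{FM1} E.~Feigin and I.~Makedonskyi, {\em Nonsymmetric
Macdonald polynomials and PBW filtration: towards the proof of the
Cherednik-Orr conjecture}, J. Combin. Theory Ser. A 135 (2015).

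\bibitem[FM2]{FM2} E.~Feigin and I.~Makedonskyi, {\em Generalized Weyl
modules, alcove paths and Macdonald polynomials}, Selecta Math. 23
(2017).

\bibitem[FMO]{FMO} E.~Feigin, I.~Makedonskyi and D.~Orr,
{\em Generalized Weyl modules and nonsymmetric $q$-Whittaker
functions}, Adv. Math. 330 (2018).

\bibitem[FL]{FL} G.~Fourier and P.~Littelmann, {\em Weyl modules,
Demazure modules, KR-modules, crystals, fusion products and limit
constructions}, Adv. Math. 211 (2007).

\bibitem[FK]{FK} I.~Frenkel and V.~Kac, {\em Basic representations of
affine Lie algebras and dual resonance models}, Invent. Math. 62
(1980).

\bibitem[Go]{Go} A.~Gornitskii, {\em Essential signatures and canonical
bases of irreducible representations of the group $G_2$}, Math. Notes
97 (2015).

\bibitem[Ha]{Ha} C.~Hague, {\em The induced PBW filtration, Frobenius
splitting of double flag varieties, and Wahl's conjecture}, arXiv
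preprint.

\bibitem[Ka]{Ka} S.~Kato, {\em Demazure character formula for
semi-infinite flag varieties}, Math. Ann. 371 (2018).

\bibitem[Ku]{Ku} S.~Kumar, {\em Proof of Wahl's conjecture on
surjectivity of the Gaussian map for flag varieties}, Amer. J. Math.
114 (1992).

\bibitem[LMP]{LMP} V.~Lakshmibai, V.~B.~Mehta and A.~J.~Parameswaran,
{\em Frobenius splittings and blow-ups}, J. Algebra 208 (1998).

\bibitem[LT]{LT} N.~Lauritzen and J.~F.~Thomsen, {\em Maximal
compatible splitting and diagonals of Kempf varieties}, Ann. Inst.
Fourier 61 (2011).

\bibitem[MP]{MP} V.~B.~Mehta and A.~J.~Parameswaran, {\em On Wahl's
conjecture for the Grassmannians in positive characteristic},
Internat. J. Math. 8 (1997).

\bibitem[Th]{Th} J.~F.~Thomsen, {\em A proof of Wahl's conjecture in
the symplectic case}, Transform. Groups 18 (2013).

\end{thebibliography}
\end{document}
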